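\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\hub}{\mathsf{hub}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Draw}{\textsc{Draw}}
\newcommand{\Insert}{\textsc{Insert}}

\title{Sampling and Counting Latin Transversals and Graph Packings\\ via a Randomized Involution Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sampling and counting version of the Erd\H{o}s--Spencer local lemma for permutations. Suppose that some pairs of cells of an $n\times n$ board conflict, and that each cell has at most $n/25$ conflicts. We sample a uniformly random conflict-free permutation, up to total variation error $e^{-\Omega(n)}$, in expected time linear in the size of the input. We also give an FPRAS for the number of such permutations. The degree bound is optimal up to the constant, since existence is NP-hard with $2n$ conflicts per cell. In comparison, a condition of the form $p\Delta^2\lesssim 1$, the benchmark for sampling local lemmas, allows only a bounded number of conflicts per cell.

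As applications, we sample and approximately count the Latin transversals of any array in which no symbol occurs more than $n/25$ times, and the packings of any two $n$-vertex graphs whose maximum degrees have product at most $n/25$. Both hypotheses are within a constant factor of the classical existence conditions. The proof builds an absolutely convergent signed expansion for the probability of a conflict. Every cancellation in it is realized by a local switch, and following these switches turns the expansion into a sampler.
\end{abstract}

\section{Introduction}

A \emph{Latin transversal} of an $n\times n$ array is a set of $n$ cells, one in each row and column, that carry distinct symbols. A \emph{packing} of two graphs $G_1,G_2$ on $[n]$ is a permutation of $[n]$ that sends no edge of $G_1$ to an edge of $G_2$. Both are instances of the following problem. Identify a permutation $\pi$ with the set of cells $\{(i,\pi(i))\}$, and let $\Gamma$ be a graph on the $n^2$ cells, whose edges are called \emph{conflicts}. The objects of interest are the elements of
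\[
\Omega(\Gamma)=\{\pi : \text{no two cells of $\pi$ conflict}\}.
\]
For transversals, two cells conflict when they carry the same symbol. For packings, $(a,x)$ conflicts with $(b,y)$ when $ab\in E(G_1)$ and $xy\in E(G_2)$.

Existence is well understood when the maximum degree $D$ of $\Gamma$ is a small multiple of $n$. Sauer and Spencer \cite{SS78} showed that graphs with maximum degrees $\Delta_1,\Delta_2$ pack if $2\Delta_1\Delta_2<n$. Erd\H{o}s and Spencer \cite{ES91} introduced the lopsided local lemma to show that a Latin transversal exists if no symbol occurs more than $(n-1)/16$ times. Their argument applies to any conflict graph \cite{LS07}, and the constant was later improved to $27/256$ \cite{BFPS11}. Harris and Srinivasan \cite{HS17} showed how to find such a permutation in polynomial time, but their output is not uniform.

Much less is known about sampling and counting. Write $p$ for the probability of a bad event and $\Delta$ for the dependency degree. In product spaces, a line of work starting with \cite{Moi19} recently reached the condition $p\Delta^2\lesssim1$ \cite{LWYZZ26,Ach26,JMP26}, which matches known hardness results \cite{BGGGS19,GGW23}. He, Qiu and Sun \cite{HQS24} posed the corresponding problem for the lopsided local lemma. They solved it for permutations with general disjunctive constraints under the condition $p\Delta^{786}\lesssim1$. For a $D$-regular conflict graph, however, $p\approx n^{-2}$ and $\Delta\asymp nD$. Thus even the condition $p\Delta^2\lesssim1$ would cover only $D=O(1)$, whereas the Erd\H{o}s--Spencer regime is $D=\Theta(n)$. Plain rejection sampling works for $D=O(\log n)$. To our knowledge, no polynomial-time sampler or approximate counter was known for general conflict graphs with $D=cn$, for any constant $c>0$.

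In this work, we give both algorithms for $c=1/25$. For pairwise conflicts on a permutation, sampling and approximate counting are therefore tractable under the same degree condition as existence, up to the value of the constant.

\subsection{Our results}

\paragraph{Conflict-free permutations.}
Our main result concerns arbitrary conflict graphs.

\begin{theorem}[See Theorems \ref{thm:sample} and \ref{thm:count} for more general statements]\label{thm:main}
Let $\Gamma$ be a conflict graph on the $n\times n$ board with $M$ conflicts and maximum degree at most $n/25$.
\begin{enumerate}
\item One can sample from the uniform distribution on $\Omega(\Gamma)$, with total variation error at most $e^{-n/500}$, in expected time $O(n^2+M)$.
\item There is an FPRAS for $|\Omega(\Gamma)|$.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $1/25$ cannot be replaced by $2$ unless $\mathrm{NP}=\mathrm{RP}$. Packing the $n$-cycle with the complement of a graph $G$ gives a conflict graph of degree less than $2n$, and this instance has a solution exactly when $G$ is Hamiltonian.
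\end{remark}

\paragraph{Latin transversals and graph packings.}
Specializing to the two classical problems gives the following.

\begin{corollary}\label{cor:latin}
For $n\times n$ arrays in which no symbol occurs more than $n/25$ times, there is an FPRAS for the number of Latin transversals. A uniform Latin transversal can be sampled with error $e^{-n/500}$ in expected time $O(n^3)$.
\end{corollary}

\begin{corollary}\label{cor:pack}
For pairs of $n$-vertex graphs with $\Delta_1\Delta_2\le n/25$, there is an FPRAS for the number of packings. A uniform packing can be sampled with error $e^{-n/500}$ in expected time $O(n^2+|E(G_1)||E(G_2)|)$.
\end{corollary}

Equivalently, we can sample and count the embeddings of any spanning graph of maximum degree $\Delta_1$ into any graph of minimum degree at least $n-1-n/(25\Delta_1)$. The embedded graph may be an expander, and $\Delta_1$ may grow with $n$.

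\paragraph{Several permutations.}
The proof also handles $r$ permutations of $[n]$ with conflicts among them, at the cost of a factor $r$ in the error. For example, give each vertex of a graph a list of $n$ colors. A \emph{list packing} is a sequence of $n$ proper list colorings in which every vertex receives each color of its list once. Camrud, Davies, Karduna and Lee \cite{CDKL24} sample and count list packings when $n\ge Cd^2$, where $d$ is the maximum degree. We obtain a linear dependence on $d$ once the lists have logarithmic size.

\begin{corollary}\label{cor:list}
There is an absolute constant $n_0$ with the following property. Consider a graph with $r$ vertices and maximum degree $d$, let $\varepsilon\in(0,1)$, and suppose the lists have size $n\ge\max\{25d,\ 500\log(r/\varepsilon),\ n_0\}$. Then list packings can be sampled with total variation error $\varepsilon$, and counted with relative error $\varepsilon$, in expected time $\mathrm{poly}(r,n,1/\varepsilon)$.
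\end{corollary}

\begin{remark}
Our hypothesis bounds the number of conflicts at each cell, which is stronger than bounding the number in each row and column. We treat only bad events with two cells, and our constant is smaller than the existence constants above. We leave open the extension to larger bad events and the optimal constant.
\end{remark}

\subsection{Techniques}

The main obstacle is that the hypothesis does not survive conditioning. Fixing $26$ cells can forbid an entire row. Hence the usual reductions between sampling and counting leave the class of instances we can handle. Our proof never uses the local lemma in a conditioned instance.

\paragraph{A convergent signed expansion.}
We work with sets of partial permutations described by \emph{holes}, which are unused rows and columns, and \emph{pins}, which are cells required to be present. Two identities relate these sets. The first turns a pin into a hole, by inclusion--exclusion over the cells that conflict with it. The second removes a hole by a random switching. Each identity has one main term, which is closer to the set of all solutions, and error terms with more holes or pins. In a suitable weighted norm both identities are strict contractions. Iterating them expresses the probability of a conflict as an absolutely convergent series with explicit coefficients. Monte Carlo evaluation of the series gives the counting algorithm.

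\paragraph{From cancellation to transport.}
Each identity is proved by an involution that changes a bounded number of cells. We chain these involutions together. A permutation that contains an unwanted conflict moves down the expansion along positive terms and up along negative terms, until it emerges again as a full permutation. The absolute values of the coefficients form a flow for this walk. Convergence of the series then bounds both the running time and the density of the output.

\paragraph{Avoiding the normalizing constant.}
To balance the flow, the walk must sometimes enter a negative term from a full permutation. The right probability depends on an infinite sum that we cannot compute. We realize it exactly by a race between a fair coin and a random descent of the expansion. This is why the sampling error is exponentially small, although the expected time per conflict is constant.

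\subsection{Further related work}

Chaining sign-reversing involutions is the involution principle of Garsia and Milne \cite{GM81}. Replacing a bijection by a reversible random map is called bijectivization by Bufetov and Petrov \cite{BP19}. Our linear identities are in the spirit of the Kirkwood--Salsburg equations \cite{Rue69}, and the move that removes a hole is a switching of the kind used by McKay and Wormald \cite{MW91}. Convergent expansions have been evaluated by Monte Carlo in other settings; see, e.g., \cite{SA26}. Inserting constraints one at a time and repairing the sample locally is the approach of dynamic sampling \cite{FVY21}, and the race is a Bernoulli race in the sense of \cite{DHKN21}. The only estimate we take from the local lemma is Lemma \ref{lem:lll}, which is the argument of \cite{ES91,LS07}.

\subsection{Organization}

Section \ref{sec:prelim} introduces holes, pins and signed expansions. Section \ref{sec:expand} proves the two identities, and Section \ref{sec:tree} iterates them. Section \ref{sec:sample} gives the sampler. Section \ref{sec:count} gives the counting algorithm and derives the results stated above.

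\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ exceeds a sufficiently large absolute constant $n_0$, we assume $1\le r\le e^{n/500}$, and $D=\lfloor n/25\rfloor$. Arithmetic operations, memory accesses, uniform random indices and coin tosses of a computed bias have unit cost.

\subsection{Boards, holes and pins}

The \emph{board} consists of $r$ disjoint $n\times n$ blocks of cells. A \emph{line} is a row or column of a block. A \emph{matching} is a set of cells no two of which share a line, so perfect matchings are $r$-tuples of permutations. We fix an order on cells and on lines.

A \emph{conflict graph} $F$ is a set of matchings of size two such that every cell lies in at most $D$ of them. Write $N(e)$ for the set of cells that conflict with $e$. Let $\Omega(F)$ be the set of conflict-free perfect matchings and let $Z(F)=|\Omega(F)|$. We write $Z$ when $F$ is clear.

A \emph{hole set} $H$ is a set of lines that contains equally many rows and columns from each block. Its size $|H|$ is its number of rows. A cell \emph{avoids} $H$ if neither of its lines is in $H$. For such a cell $e$, the hole set $H+e$ is $H$ together with the two lines of $e$. Let $\Omega_H$ be the set of conflict-free matchings that cover exactly the lines outside $H$.

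\begin{definition}[Types]
A \emph{type} is a pair $\tau=(H,S)$, where $H$ is a hole set and $S$ is a conflict-free matching whose cells avoid $H$. The cells of $S$ are called \emph{pins}. We put
\[
\Omega_\tau=\{X\in\Omega_H: S\subseteq X\},\qquad |\tau|=|H|+|S|,\qquad
W(\tau)=\Bigl(\frac{1.5}{n}\Bigr)^{|H|}\Bigl(\frac{1.65}{n}\Bigr)^{|S|}.
\]
\end{definition}

\subsection{Local lemma estimates}

We include a proof of the next lemma in Appendix \ref{app:lll}.

\begin{lemma}\label{lem:lll}
For every conflict graph, $Z\ge e^{-rn/30}(n!)^r$. For every hole set $H$ of size $h<n$,
\[
|\Omega_H|\le\Bigl(\frac{1.11}{n-h}\Bigr)^hZ.
\]
\end{lemma}

\begin{corollary}\label{cor:apriori}
If $|\tau|\le n/15$, then $|\Omega_\tau|\le 0.8^{|\tau|}\,W(\tau)\,Z$.
\end{corollary}
\begin{proof}
Deleting the pins injects $\Omega_\tau$ into $\Omega_{H'}$ for a hole set $H'$ of size $|\tau|$. Since $1.11\cdot15/14<1.2$, Lemma \ref{lem:lll} gives $|\Omega_\tau|\le(1.2/n)^{|\tau|}Z$. Finally, $W(\tau)\ge(1.5/n)^{|\tau|}$.
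\end{proof}

\subsection{Signed expansions}

\begin{definition}[Expansion]\label{def:expansion}
An \emph{expansion} of a type $\tau$ has a finite set of \emph{children} $c$, each with a type $\tau_c$ and a coefficient $a_c\ne0$. On the set
\[
\G=(\{*\}\times\Omega_\tau)\ \cup\ \bigcup_c(\{c\}\times\Omega_{\tau_c}),
\]
define weights $w(*,X)=1$ and $w(c,X)=-a_c$. The expansion also specifies a Markov kernel $K$ on $\G$ such that, for all $x,y\in\G$,
\begin{equation}\label{eq:kernel}
K(x,y)>0\ \Longrightarrow\ w(x)w(y)<0,\qquad\qquad |w(x)|\,K(x,y)=|w(y)|\,K(y,x).
\end{equation}
\end{definition}

Summing the second equation over all $x$ with $w(x)>0$ and all $y$ with $w(y)<0$ shows that the total weight is zero. That is,
\begin{equation}\label{eq:identity}
|\Omega_\tau|=\sum_ca_c\,|\Omega_{\tau_c}|.
\end{equation}

\section{Contracting expansions}\label{sec:expand}

In this section we fix a conflict graph and show that every small nontrivial type has an expansion that contracts $W$.

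\begin{theorem}\label{thm:expand}
Every type $\tau$ with $1\le|\tau|\le n/100$ has an expansion with the following properties.
\begin{enumerate}
\item Every child satisfies $|\tau_c|\le|\tau|+D+1$.
\item $\sum_c|a_c|\,W(\tau_c)\le0.98\,W(\tau)$.
\item One step of $K$ can be performed in time $O(n^2)$. In expected time $O(n^2)$, one can return each child $c$ with probability exactly $|a_c|W(\tau_c)/W(\tau)$, and return nothing otherwise.
\end{enumerate}
\end{theorem}

We use one construction when $\tau$ has a pin and another when it does not. In both, a listed child is omitted if its pair $(H,S)$ is not a type. No matching satisfies the requirements of such a pair, so the omission does not affect $\G$. When $Y\cap N(e)\neq\emptyset$, let $g_e(Y)$ be the first cell of this intersection.

\subsection{Releasing a pin}

Let $\tau=(H,S)$ with $S\ne\emptyset$, and let $e$ be the first cell of $S$. For each $T\subseteq N(e)$ there is a child with
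\[
\text{type }\bigl(H+e,\ (S\setminus\{e\})\cup T\bigr)\quad\text{and coefficient }(-1)^{|T|}.
\]
Note that $T\cap S=\emptyset$, because $S$ is conflict-free.

\begin{lemma}\label{lem:release}
These children admit a kernel satisfying \eqref{eq:kernel}.
\end{lemma}
\begin{proof}
The elements of $\G$ that belong to children are the pairs $(T,Y)$ with $Y\in\Omega_{H+e}$, $S\setminus\{e\}\subseteq Y$ and $T\subseteq Y\cap N(e)$. If $Y\cap N(e)=\emptyset$, then $T=\emptyset$, and we pair $(\emptyset,Y)$ with $(*,Y\cup\{e\})$. This uses each element of $\{*\}\times\Omega_\tau$ once. Otherwise we pair $(T,Y)$ with $(T\triangle\{g_e(Y)\},Y)$. In each pair the weights are $+1$ and $-1$. Let $K$ be this involution.
\end{proof}

\subsection{Filling a hole}

Let $\tau=(H,\emptyset)$ with $H\ne\emptyset$. Choose the first row $i$ of $H$, and the first column $j$ of $H$ in the same block. Write $H=G+(i,j)$. Within that block, let $J$ be the set of columns outside $G$ and let $I$ be the set of rows outside $H$. Put $m=|J|$. Then $j\in J$, $|I|=m-1$, and $0.99n\le m\le n$.

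There are four families of children. In the last three, $T$ ranges over the nonempty subsets of $N(e)$, where $e$ is the \emph{probe} cell shown in the table.
\[
\begin{array}{c|c|c|c|c}
\text{family}&\text{indices}&\text{probe }e&\text{type}&\text{coefficient}\\\hline
0&&&(G,\emptyset)&1/m\\
1&j'\in J&(i,j')&(G+(i,j'),\,T)&-(-1)^{|T|}/m\\
2&i'\in I,\ j'\in J\setminus\{j\}&(i',j)&(H+(i',j'),\,T)&-(-1)^{|T|}/m\\
3&i'\in I,\ j'\in J\setminus\{j\}&(i',j')&(H+(i',j'),\,T)&(-1)^{|T|}/m
\end{array}
\]

\begin{lemma}\label{lem:fill}
These children admit a kernel satisfying \eqref{eq:kernel}.
\end{lemma}
\begin{proof}
Split each $(*,X)$ into $m$ copies $(X,j')\in\Omega_H\times J$ of weight $1/m$. All weights are now $\pm1/m$, and we construct an involution that reverses their signs.

An element of family 1, 2 or 3 consists of its indices, a matching $Y$, and a nonempty set $T\subseteq Y\cap N(e)$. If $T\ne\{g_e(Y)\}$, pair it with the element in which $T$ is replaced by $T\triangle\{g_e(Y)\}$. To describe the unpaired elements, put
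\begin{align*}
U&=\{(i',j',Y): i'\in I,\ j'\in J\setminus\{j\},\ Y\in\Omega_{H+(i',j')}\},\\
V&=\{(j',Y): j'\in J,\ Y\in\Omega_{G+(i,j')}\}.
\end{align*}
Let $\Bad_1\subseteq V$ and $\Bad_2,\Bad_3\subseteq U$ consist of the elements for which $Y$ meets $N(i,j')$, $N(i',j)$ and $N(i',j')$, respectively. The unpaired elements of family $\ell$ correspond bijectively to $\Bad_\ell$. They have $|T|=1$. Hence the remaining elements of positive weight form $(\Omega_H\times J)\sqcup\Bad_3$, and those of negative weight form $\Omega_G\sqcup\Bad_1\sqcup\Bad_2$.

We match these two sets by composing three bijections,
\[
(\Omega_H\times J)\sqcup\Bad_3\ \longrightarrow\ \Omega_H\sqcup U\ \longrightarrow\ V\sqcup\Bad_2\ \longrightarrow\ \Omega_G\sqcup\Bad_1\sqcup\Bad_2 .
\]
\begin{enumerate}
\item Send $(X,j)$ to $X$. For $j'\ne j$, let $(i',j')$ be the cell of $X$ in column $j'$, and send $(X,j')$ to $(i',j',X\setminus\{(i',j')\})$. The latter images are exactly $U\setminus\Bad_3$. Leave $\Bad_3$ fixed.
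\item Send $X\in\Omega_H$ to $(j,X)$. Send $(i',j',Y)\in U\setminus\Bad_2$ to $(j',Y\cup\{(i',j)\})$. The latter images are exactly the elements of $V$ with $j'\ne j$, since such a matching has a unique cell in column $j$. Leave $\Bad_2$ fixed.
\item Send $(j',Y)\in V\setminus\Bad_1$ to $Y\cup\{(i,j')\}$. The images are exactly $\Omega_G$, since such a matching has a unique cell in row $i$. Leave $\Bad_1$ and $\Bad_2$ fixed.
\end{enumerate}
This completes the involution. From $(*,X)$, the kernel $K$ chooses $j'\in J$ uniformly and applies the involution to $(X,j')$. From any other element it applies the involution, and forgets $j'$ if the result lies in $\Omega_H\times J$. Whenever $K(x,y)>0$, the weights have opposite signs and $|w(x)|K(x,y)=|w(y)|K(y,x)=1/m$. This proves \eqref{eq:kernel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expand}}

\begin{proof}
The first property is immediate from the lists of children. For the second, put
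\[
z=\frac{1.65}{n},\qquad s=(1+z)^D-1\le e^{0.066}-1<0.0683 .
\]
For every cell $e$ we have $\sum_{\emptyset\ne T\subseteq N(e)}z^{|T|}\le s$. When a pin is released,
\begin{equation}\label{eq:mass1}
\sum_c\frac{|a_c|W(\tau_c)}{W(\tau)}\le\frac{1.5}{1.65}\,(1+s)<0.98 .
\end{equation}
When a hole is filled, the four families give
\begin{equation}\label{eq:mass2}
\sum_c\frac{|a_c|W(\tau_c)}{W(\tau)}\le\frac{n}{1.5\,m}+s+2\cdot\frac{1.5\,(m-1)^2}{mn}\,s\le\frac1{1.485}+4s<0.95 .
\end{equation}

For the third property, store the current matching in arrays indexed by lines. A step of $K$ scans a bounded number of sets $N(e)$, changes a bounded number of cells, and writes down one type. This takes time $O(n^2)$.

To draw a child, pad each $N(e)$ with dummy cells to size exactly $D$. A random subset $T$ that includes each element independently with probability $z/(1+z)$ has law proportional to $z^{|T|}$. When releasing a pin, draw such a $T$ with probability $1.5(1+s)/1.65$, and otherwise return nothing. When filling a hole, choose a family with the probability given by its term in the middle expression of \eqref{eq:mass2}. Then choose its indices uniformly, and draw $T$ conditioned on being nonempty. This takes $O(1)$ attempts in expectation, since $s$ is bounded away from zero. Return nothing if $T$ contains a dummy or the result is not a type, which can be checked in time $O(n^2)$. Each child then has the required probability.
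\end{proof}

\section{The expansion tree}\label{sec:tree}

We now apply Theorem \ref{thm:expand} recursively to describe the effect of one new conflict. Let $F$ be a conflict graph, and let $B\notin F$ be such that $F+B$ is also a conflict graph. All types in this section refer to $F$, and $Z=Z(F)$.

Form a rooted tree whose nodes $v$ carry a type $\tau_v$ and a coefficient $A_v$. The root has type $(\emptyset,B)$ and coefficient $1$. A node of size zero is a \emph{good leaf}, and a node of size greater than $n/100$ is a \emph{large leaf}. Every other node $v$ is \emph{internal}. It has one child $vc$ for each child $c$ in the expansion of $\tau_v$, with type $\tau_c$ and coefficient $A_{vc}=A_va_c$. The tree may be infinite.

We call $v$ positive or negative according to the sign of $A_v$, and write $\Omega_v=\Omega_{\tau_v}$. At a good leaf, $\Omega_v=\Omega(F)$. Let $\alpha_+$ and $\alpha_-$ be the sums of $|A_v|$ over the positive and the negative good leaves, and put
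\[
\alpha=\alpha_+-\alpha_-,\qquad\lambda=\frac1{1-\alpha},\qquad\rho=\frac{137}{n^2}\,0.8^{n/100}.
\]

\begin{lemma}\label{lem:tree}
The tree has the following properties.
\begin{enumerate}
\item $\alpha_++\alpha_-\le137/n^2$. In particular, $0<\lambda\le2$.
\item $\sum_v|A_v||\Omega_v|\le137Z/n^2$, and the large leaves contribute at most $\rho Z$ to this sum.
\item $Z(F+B)=(1-\alpha-\delta)Z$ for some $\delta$ with $|\delta|\le\rho$.
\item There is a procedure \Draw{} with expected running time $O(1)$ that returns each good leaf $v$ with probability exactly $|A_v|$, and otherwise returns nothing.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:expand}, the sum of $|A_v|W(\tau_v)$ over the nodes at depth $t$ is at most $0.98^t(1.65/n)^2$. Therefore
\begin{equation}\label{eq:total}
\sum_v|A_v|\,W(\tau_v)\le50\,(1.65/n)^2\le137/n^2 .
\end{equation}
Good leaves have $W=1$, which gives the first claim. Every node has size at most $n/100+D+1\le n/15$. So the second claim follows from \eqref{eq:total} and Corollary \ref{cor:apriori}.

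Iterating \eqref{eq:identity} expresses $|\Omega_\rt|$ as the sum of $A_v|\Omega_v|$ over the nodes at depth $t$ and the leaves at smaller depth. The contribution of depth $t$ tends to zero by the second claim. Hence $|\Omega_\rt|=\alpha Z+\sum_{v\text{ large}}A_v|\Omega_v|$. Since $Z(F+B)=Z-|\Omega_\rt|$, the third claim follows.

The procedure \Draw{} starts at the root with probability $(1.65/n)^2$, and otherwise returns nothing. At an internal node it draws a child as in Theorem \ref{thm:expand}, giving up if none is returned. At a leaf it stops, and returns the leaf if it is good. The probabilities telescope, so it reaches each node $v$ with probability $|A_v|W(\tau_v)$. By \eqref{eq:total}, it visits $O(n^{-2})$ nodes in expectation, each at expected cost $O(n^2)$.
\end{proof}

We record one estimate for later use. A conflict graph has $M\le rn^3/50$ conflicts, and $0.8^{1/100}<e^{-1/450}$. For $n\ge n_0$ this gives
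\begin{equation}\label{eq:error}
32M\rho\le88\,rn\,e^{-n/450}\le re^{-n/500}\le1 .
\end{equation}

\section{Sampling conflict-free permutations}\label{sec:sample}

The main result of this section is the following.

\begin{theorem}\label{thm:sample}
Let $\Gamma$ be a conflict graph with $M$ conflicts on a board with $r$ blocks. There is an algorithm with expected running time $O(rn^2+M)$ whose output is within total variation distance $re^{-n/500}$ of the uniform distribution on $\Omega(\Gamma)$.
\end{theorem}

The algorithm inserts the conflicts one at a time. We first describe a single insertion, in the notation of Section \ref{sec:tree}.

\subsection{The insertion walk}

The \emph{positions} of the walk are the pairs $(\hub,Y)$ with $Y\in\Omega(F)$, and the pairs $(v,X)$ with $v$ a node of the tree and $X\in\Omega_v$. For an internal node $u$, let $\G_u,w_u,K_u$ be the data of its expansion. We identify $(*,X)\in\G_u$ with the position $(u,X)$, and $(c,X)\in\G_u$ with the position $(uc,X)$.

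On input $Y\in\Omega(F)$, the procedure \Insert{} starts at $(\hub,Y)$ and obeys these rules.
\begin{enumerate}
\item At $(\hub,Y)$, repeat the following until the walk moves or stops. Toss a fair coin. On heads, output $Y$ and stop if $B\not\subseteq Y$, and move to $(\rt,Y)$ if $B\subseteq Y$. On tails, call \Draw{}, and move to $(v,Y)$ if it returns a negative leaf $v$.
\item At $(v,X)$ with $v$ a positive leaf, move to $(\hub,X)$ if $v$ is good, and fail if $v$ is large.
\item At $(v,X)$ with $v$ positive and internal, take a step of $K_v$.
\item At $(v,X)$ with $v$ negative, take a step of $K_u$, where $u$ is the parent of $v$.
\end{enumerate}
The current node is stored as the stack of its ancestors, so the tree is never built. In rule 1, the repetition ends with heads with probability $1/(1+\alpha_-)$. It ends at a given negative good leaf $v$ with probability $|A_v|/(1+\alpha_-)$.

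The next lemma shows that a pointwise bound on the law of the input is passed on to the output.

\begin{lemma}\label{lem:insert}
Suppose the input of \Insert{} is distributed according to a sub-probability measure that gives mass at most $\theta$ to each element of $\Omega(F)$. Then:
\begin{enumerate}
\item each element of $\Omega(F+B)$ is output with probability at most $\lambda\theta$, and nothing else is output;
\item the walk fails with probability at most $\lambda\rho\,\theta Z$;
\item the expected running time is $O(\theta Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be the substochastic transition kernel of the walk on positions. Define a measure on positions by
\[
\Phi(\hub,Y)=\lambda(1+\alpha_-),\qquad\Phi(v,X)=\lambda|A_v|,
\]
and let $\mathbf 1_\hub$ give mass one to each position at the hub. We claim that
\begin{equation}\label{eq:flow}
\mathbf 1_\hub+\Phi Q\le\Phi .
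\end{equation}

Give each $x\in\G_u$ the \emph{charge} $A_uw_u(x)$. A position $(v,X)$ has charge $A_v$ in $\G_v$ if $v$ is internal. It has charge $-A_v$ in the set of its parent if $v$ is not the root. Rules 3 and 4 thus say that a position uses the kernel $K_u$ exactly when it has positive charge in $\G_u$. By \eqref{eq:kernel}, the kernel sends it to an element of negative charge. Conversely, if $y\in\G_u$ has negative charge, then every $x$ with $K_u(x,y)>0$ has positive charge. The mass that $y$ receives through $K_u$ is therefore
\[
\sum_{x\in\G_u}\lambda|A_u|\,|w_u(x)|\,K_u(x,y)=\lambda|A_u|\,|w_u(y)|\sum_{x\in\G_u}K_u(y,x)=\Phi(y).
\]
This gives equality in \eqref{eq:flow} at every positive node other than the root and at every negative internal node. Indeed, each such position has negative charge in exactly one set $\G_u$, and it receives no mass from the hub. The other positions have negative charge in no set $\G_u$, and we check them directly.
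\begin{itemize}
\item A position at the root receives $\lambda$ from the hub.
\item A position at a negative good leaf $v$ receives $\lambda|A_v|$ from the hub.
\item A position at a negative large leaf receives nothing.
\item A position at the hub receives $\lambda\alpha_+$ from the positive good leaves. Moreover $1+\lambda\alpha_+=\lambda(1+\alpha_-)$, since $\lambda(1-\alpha)=1$.
\end{itemize}
This proves \eqref{eq:flow}.

By induction, \eqref{eq:flow} gives $\sum_{t=0}^{T}\mathbf 1_\hub Q^t\le\Phi$ for every $T$. The initial law is at most $\theta\mathbf 1_\hub$. Hence the expected number of visits to any position $x$ is at most $\theta\Phi(x)$.

A visit to $(\hub,Y)$ with $B\not\subseteq Y$ outputs $Y$ with probability $1/(1+\alpha_-)$, which proves the first claim. Failure requires a visit to a large leaf, so the second claim follows from Lemma \ref{lem:tree}.

For the third claim, the expected number of visits to the hub is $O(\theta Z)$. Each calls \Draw{} at most once in expectation, and so costs $O(1)$. By Lemma \ref{lem:tree}, the expected number of visits to the tree is $O(\theta Z/n^2)$, and each costs $O(n^2)$. In particular, the walk ends almost surely.
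\end{proof}

\subsection{Proof of Theorem \ref{thm:sample}}

\begin{proof}
List the conflicts as $B_1,\dots,B_M$. Let $F_t=\{B_1,\dots,B_t\}$ and $Z_t=Z(F_t)$. Start from $r$ independent uniform permutations. For $t=1,\dots,M$, run \Insert{} for the pair $(F_{t-1},B_t)$ and add $B_t$ to the adjacency lists. If any call fails, output a failure symbol.

Let $\alpha_t,\lambda_t,\delta_t$ be the quantities of Section \ref{sec:tree} at stage $t$, and put $\theta_t=(n!)^{-r}\lambda_1\cdots\lambda_t$. By Lemma \ref{lem:insert} and induction, each element of $\Omega(F_t)$ is the state after stage $t$ with probability at most $\theta_t$. By Lemma \ref{lem:tree} and \eqref{eq:error},
\begin{equation}\label{eq:theta}
\theta_tZ_t=\prod_{q\le t}\lambda_q(1-\alpha_q-\delta_q)=\prod_{q\le t}(1-\lambda_q\delta_q)\in[\,1-2M\rho,\ 1+4M\rho\,].
\end{equation}
In particular $\theta_tZ_t\le2$. So each stage takes expected time $O(1)$ and fails with probability at most $4\rho$. Initialization takes time $O(rn^2)$.

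The total variation distance is the total mass by which the output law exceeds the uniform law. The failure symbol contributes at most $4M\rho$. The elements of $\Omega(\Gamma)$ contribute at most $4M\rho$, by \eqref{eq:theta}. The theorem follows from \eqref{eq:error}.
\end{proof}

\section{Approximate counting and applications}\label{sec:count}

The counting algorithm uses only the procedure \Draw{}.

\begin{theorem}\label{thm:count}
Let $\Gamma$ be a conflict graph on a board with $r$ blocks, and let $re^{-n/500}\le\varepsilon<1$. In expected time $O(r^2n^4/\varepsilon^2)$, one can compute a number that lies in $(1\pm\varepsilon)Z(\Gamma)$ with probability at least $0.9$.
\end{theorem}
\begin{proof}
Keep the notation of the previous proof, and put $L=\lceil1000\,rn/\varepsilon^2\rceil$. At stage $t$, run \Draw{} independently $L$ times. Score each run by the sign of the returned leaf, or by zero if there is none, and let $\hat\alpha_t$ be the average score. By Lemma \ref{lem:tree}, $\hat\alpha_t$ has mean $\alpha_t$ and variance at most $137/(n^2L)$. Output
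\[
\hat Z=(n!)^r\prod_{t=1}^M(1-\hat\alpha_t).
\]
The factors are independent, so $\mathbb E\hat Z=1/\theta_M$. By \eqref{eq:theta} and \eqref{eq:error}, this lies in $(1\pm\varepsilon/8)Z(\Gamma)$. Since $\lambda_t\le2$,
\[
\frac{\operatorname{Var}\hat Z}{(\mathbb E\hat Z)^2}=\prod_{t=1}^M\bigl(1+\lambda_t^2\operatorname{Var}\hat\alpha_t\bigr)-1\le\exp\Bigl(\frac{548M}{n^2L}\Bigr)-1\le0.012\,\varepsilon^2 .
\]
By Chebyshev's inequality, $\hat Z\in(1\pm\varepsilon/2)\mathbb E\hat Z$ with probability at least $0.95$. The expected running time is $O(rn^2+ML)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Conflicts between cells on a common line are irrelevant and can be discarded. Instances with $n<n_0$ are solved by enumeration; they have a solution by the lopsided local lemma \cite{ES91,LS07}. For $n\ge n_0$, the first part is Theorem \ref{thm:sample} with $r=1$.

Theorem \ref{thm:count} gives the second part when $\varepsilon\ge e^{-n/500}$. We cut the algorithm off after ten times its expected running time, which leaves success probability at least $0.8$. Now suppose $\varepsilon<e^{-n/500}$. By Lemma \ref{lem:lll}, a uniform permutation is conflict-free with probability at least $e^{-n/30}\ge\varepsilon^{17}$. Testing $O(\varepsilon^{-19})$ uniform permutations then estimates this probability to relative error $\varepsilon$.
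\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:latin}, \ref{cor:pack} and \ref{cor:list}]
For Latin transversals, each cell has fewer than $n/25$ conflicts, so $M=O(n^3)$. For packings, the cell $(a,x)$ has $\deg_{G_1}(a)\deg_{G_2}(x)\le\Delta_1\Delta_2$ conflicts, and $M=2|E(G_1)||E(G_2)|$. Both results follow from Theorem \ref{thm:main}.

For list packings, use one block per vertex, with rows indexed by the $n$ colorings and columns by the colors in its list. Two cells conflict when their vertices are adjacent and they name the same coloring and the same color. Each cell has at most $d\le n/25$ conflicts, and $re^{-n/500}\le\varepsilon$. Theorems \ref{thm:sample} and \ref{thm:count} apply.
\end{proof}

\appendix
\section{Deferred proof from Section \ref{sec:prelim}}\label{app:lll}

\begin{proof}[Proof of Lemma \ref{lem:lll}]
We write $\Omega_H(F)$ to show the dependence on the conflict graph. Let $F\setminus H$ be the set of conflicts of $F$ whose two cells both avoid $H$. If $|H|=h$, it omits at most $2hnD$ conflicts of $F$. We first show that, for $h<n$,
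\begin{equation}\label{eq:insert}
(n-h)^h\,|\Omega_H(F)|\le Z(F\setminus H).
\end{equation}
Group the lines of $H$ into $h$ pairs $(i,j)$, each consisting of a row and a column of one block. Starting from $Y\in\Omega_H(F)$, process the pairs in order. For the pair $(i,j)$, choose a cell $(i',j')$ of the current matching in the same block, and replace it by $(i,j')$ and $(i',j)$. Each step has at least $n-h$ choices. The matching after the step determines both the choice and the matching before it. Every new cell lies on a line of $H$, so the final perfect matching contains no conflict of $F\setminus H$. This proves \eqref{eq:insert}.

Put $x=1.25/n^2$. Since $2nD\le0.08n^2$ and $e^{0.1}<1.11$, we have $(1-x)^{-2nD}\le1.11$ for large $n$. We claim that
\begin{equation}\label{eq:step}
Z(F)\ge(1-x)\,Z(F-B)\qquad\text{for every conflict graph $F$ and every }B\in F .
\end{equation}
We use induction on $|F|$. Let $H$ consist of the four lines of $B$. The difference $Z(F-B)-Z(F)$ counts the elements of $\Omega(F-B)$ that contain $B$, so it is at most $|\Omega_H(F-B)|$. Apply \eqref{eq:insert}, and then use the induction hypothesis to restore the at most $4nD$ omitted conflicts of $F-B$. This gives
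\[
Z(F-B)-Z(F)\le\frac{1.11^2}{(n-2)^2}\,Z(F-B)\le x\,Z(F-B)
\]
for large $n$, proving \eqref{eq:step}.

By \eqref{eq:step}, $Z(F\setminus H)\le1.11^hZ(F)$ for every hole set of size $h$. Together with \eqref{eq:insert}, this is the bound on $|\Omega_H|$. Also by \eqref{eq:step}, $Z(F)\ge(1-x)^{|F|}(n!)^r$. Since $x|F|\le rn/40$, this is at least $e^{-rn/30}(n!)^r$.
\end{proof}

\end{document}
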